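\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\DB}{\mathcal D_B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\bfu}{\mathbf u}
\newcommand{\bfU}{\mathbf U}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfz}{\mathbf z}

\begin{document}

\title[Cubic quasilinear Schr\"odinger flows via time functions]{Global solutions for cubic quasilinear Schr\"odinger flows via time functions}
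\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ifrim and Tataru proved that cubic quasilinear Schr\"odinger flows in dimension $n\geq 2$ have global, scattering solutions for small data in $H^s$, $s>\frac{n+1}2$, under an extra hypothesis of structure or of regularity when $n=2$. Their argument rests on interaction Morawetz identities, supplemented in the plane by normal form corrections.

We give a short proof based on the local conservation of mass and the constant coefficient Strichartz estimate. The mass identity is tested against time functions, which are built by maximizing line integrals over a cone of Lipschitz curves.

This yields (i) one argument for the local and the global theory in all dimensions $n\geq2$, (ii) a global $L^4_{t,x}$ bound for the paradifferential flow which loses only a quarter of a derivative, and (iii) the two dimensional theorem for all $s>\frac32$, with no structural hypothesis.
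\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns small solutions to quasilinear Schr\"odinger equations with cubic nonlinearity in $\R^n$, $n\geq2$, for data which lie in a Sobolev space and have no further decay. Global well-posedness and scattering in this setting are due to Ifrim and Tataru~\cite{IT}.

Their proof is built on interaction Morawetz identities for the mass and the momentum, and starts from the large data local theory of \cite{MMT3}. The case $n=2$ needs separate treatment, involving $U^p$ and $V^p$ spaces and normal form corrections. As far as we know this is the only proof available, along with its extension to indefinite metrics by Ifrim, Pineau and Tataru~\cite{IPT}. We have three goals:
\begin{enumerate}[label=\roman*)]
\item to replace the interaction Morawetz analysis by a single identity, the local conservation of mass.
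\item to derive the local and global theorems of \cite{IT} from it by an argument which is the same in every dimension, and which quotes nothing about Schr\"odinger equations except the Strichartz estimate for $e^{it\Delta}$.
\item to remove the additional hypotheses made in \cite{IT} when $n=2$.
\end{enumerate}

\subsection{The global well-posedness conjectures}
In \cite{IT-global}, Ifrim and Tataru conjectured that small data lead to global dispersive solutions for one dimensional flows with a cubic defocusing nonlinearity. They proved this for semilinear Schr\"odinger equations in \cite{IT-global}, and for quasilinear ones in \cite{IT-1D}. The version for $n\geq2$, formulated in \cite{IT}, drops the defocusing condition and predicts classical scattering. Some particular models in higher dimension had been treated earlier, see \cite{HLT}. The program has since reached gravity water waves \cite{IPT-waves}.

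\subsection{Quasilinear Schr\"odinger flows: local solutions}
We consider the two equations
\begin{equation}\tag{DQNLS}\label{dqnls}
iu_t+g^{jk}(u,\partial u)\partial_j\partial_k u=N(u,\partial u),\qquad u(0)=u_0,
\end{equation}
and
\begin{equation}\tag{QNLS}\label{qnls}
iu_t+g^{jk}(u)\partial_j\partial_k u=N(u,\partial u),\qquad u(0)=u_0,
\end{equation}
for $u:\R\times\R^n\to\C$. The functions $g$ and $N$ are smooth in the real sense, and $g$ is a real symmetric matrix with $g(0)=I_n$. In \eqref{qnls}, $N$ is a polynomial of degree at most two in $(\partial u,\partial\bar u)$.

\begin{definition}
Either equation is called \emph{cubic} if $g-I_n$ vanishes to second order and $N$ vanishes to third order at the origin.
\end{definition}

The local theory begins with Kenig, Ponce and Vega \cite{KPV93,KPV}, who treated smooth, decaying data using local smoothing. For cubic equations, Marzuola, Metcalfe and Tataru \cite{MMT2,MMT3} removed the decay, and solved \eqref{qnls} in $H^s$ for $s>\frac{n+3}2$; see also \cite{PT,SZ}. For small data the threshold was lowered in \cite{IT} to $s>\frac{n+1}2$ for \eqref{qnls}, and to $s>\frac{n+3}2$ for \eqref{dqnls}. Well-posedness there comprises existence, uniqueness of regular solutions and of their limits, continuous dependence, Lipschitz dependence in $L^2$, and propagation of higher regularity.

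\subsection{Quasilinear Schr\"odinger flows: global solutions}
An equation is called \emph{conservative} in \cite{IT} if the symbol of the phase rotation invariant cubic part of its nonlinearity is real on the diagonal. The global results of that paper are as follows.

\begin{theorem}[\cite{IT}]\label{t:IT}
Small data in $H^s$ for a cubic equation \eqref{qnls} yield global solutions, which stay small and scatter in $H^s$, with a scattering state depending continuously on the data, in each of the following cases:\footnote{In \cite{IPT-waves} the second case is quoted with $s\geq\frac74$. Theorem~\ref{t:main} covers either range.}
\begin{enumerate}[label=(\roman*)]
\item $n\geq3$ and $s>\frac{n+1}2$;
\item $n=2$ and $s\geq2$;
\item $n=2$, $s>\frac32$ and the equation is conservative.
\end{enumerate}
For \eqref{dqnls} each threshold is raised by one.
\end{theorem}

We prove the following statement, which contains Theorem~\ref{t:IT} and the local results above.

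\begin{theorem}\label{t:main}
Let $n\geq2$.

a) Let \eqref{qnls} be cubic, let $s>\frac{n+1}2$, and fix any $\bar s\geq s+1$. There is $\epsilon>0$ such that each $u_0$ with $\|u_0\|_{H^s}\leq\epsilon$ has a global solution $u\in C(\R;H^s)$, with these properties:
\begin{enumerate}[label=(\roman*)]
\item If $u_0\in H^\sigma$ with $s\leq\sigma\leq\bar s$, then $u\in C(\R;H^\sigma)$ and
$\|u\|_{L^\infty_tH^\sigma_x}\lesssim\|u_0\|_{H^\sigma}$.
\item The map $u_0\mapsto u$ is continuous from $H^s$ to $L^\infty(\R;H^s)$, and any two such solutions satisfy
$\|u-\tilde u\|_{L^\infty_tL^2_x}\lesssim\|u_0-\tilde u_0\|_{L^2}$.
\item Any solution in $L^\infty(J;H^{s+1})$ with data $u_0$, on an interval $J\ni0$, equals $u$ on $J$. Each $u$ is a limit in $L^\infty(\R;H^s)$ of solutions of this regularity.
\item The limits $u_\pm=\lim_{t\to\pm\infty}e^{-it\Delta}u(t)$ exist in $H^s$, and are continuous functions of $u_0$ in $H^s$.
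\end{enumerate}

b) For a cubic equation \eqref{dqnls} the same conclusions hold when $s>\frac{n+3}2$.
\end{theorem}

\begin{remark}
The constant $\epsilon$ depends on $\bar s$. In \cite{IT}, higher regularity likewise comes from frequency envelopes whose decay rate is fixed in advance. The proofs in \cite{IT} also produce bilinear bounds for nearly parallel waves, and a lossless $L^4_{t,x}$ bound when $n\geq3$. We neither use nor recover these auxiliary estimates.
\end{remark}

\begin{remark}
The signature of $g(0)$ plays no role. If $g(0)$ is diagonal with entries $\pm1$, one replaces $\Delta$ by $g^{jk}(0)\partial_j\partial_k$ and the velocity $2\xi_B$ below by $2g(0)\xi_B$, and inserts $g(0)$ in the flux in \eqref{df}. Distances between velocities and the Strichartz estimate are unchanged. So Theorem~\ref{t:main} also holds for the ultrahyperbolic flows of \cite{IPT}.
\end{remark}

\subsection{Outline of the paper}
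We keep the general plan of \cite{IT}. The equation is written as a paradifferential flow whose metric is evaluated on the low frequencies of $u$. Transversal interactions are estimated by two bilinear $L^2_{t,x}$ bounds, the others in $L^4_{t,x}$, and differences of solutions are measured in $L^2$. What changes is the way these bounds are obtained.

\medskip

\textbf{I. Time functions.} A wave with frequency in a small ball $B$ moves with nearly constant velocity. In Section~\ref{s:spaces} we measure it by the flux of its mass through the level sets of all bounded functions which increase along curves of roughly that velocity. This norm controls $\iint V|v|^2$ as soon as $V$ has bounded integrals along those curves, and the bilinear bounds follow in a few lines. The condition on $V$ is a variant of Mizohata's \cite{Miz}, and the time functions are relatives of Doi's escape functions \cite{Doi}. We construct them as value functions, by the dynamic programming principle of optimal control \cite[Chapter 10]{Evans}.

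\medskip

\textbf{II. The paradifferential expansion.} One quadrilinear inequality, proved in Section~\ref{s:exp}, bounds all source terms, both for solutions and for their differences.

\medskip

\textbf{III. The mass identity.} In Section~\ref{s:df} the new norm is propagated by the conservation of mass alone. No derivative falls on the metric. Earlier derivations of bilinear bounds from conservation laws \cite{PV,IT-1D,IT,TZ} use the momentum as well.

\medskip

\textbf{IV. Strichartz bounds by slicing.} At frequency $\lambda$, the coefficient $\lambda^2(g-I_n)$ has integral $O(\lambda)$ along the relevant curves. In Section~\ref{s:str} we cut space-time along level sets of its time function into $O(\lambda)$ slabs. On each slab the flow is a bounded perturbation of the flat one. Summing fourth powers loses $\lambda^{1/4}$ in $L^4_{t,x}$, against $\lambda^{1/2}$ in \cite{IT} for $n=2$. A balanced cubic term then contributes $\lambda^2\|u_\lambda\|_{L^4_{t,x}}^4\lesssim\lambda^{n+1}\|u_\lambda(0)\|_{L^2}^4$ to the energy, which is harmless for $s>\frac{n+1}2$.

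Adding up lossless bounds over short time intervals is an idea of Bahouri and Chemin \cite{BC} and Tataru \cite{Tat}, used for Schr\"odinger equations in \cite{BGT,ST}. In \cite{Tat} the intervals are adapted to the coefficients, and in \cite{ST} local smoothing absorbs cutoff errors. The point here is that curved slabs can be used in place of time intervals, and that their number does not grow with the length of time.

\medskip

\textbf{V. The solutions.} These are obtained in Section~\ref{s:gwp} as limits of frequency truncated flows, which are ordinary differential equations. No earlier local theory or nontrapping argument is needed.

\section{Notations and preliminaries}

We allow $u$ in \eqref{qnls} to take values in $\C^d$, with the same metric acting on every component. This will let us treat \eqref{dqnls} as a special case. A bold letter such as $\bfu$ denotes a component of $u$ or of $\bar u$. We write $\la v,w\ra=\int v\cdot\bar w\,dx$, and call the support of the spatial Fourier transform the \emph{spectrum}. Implicit constants may depend on $n,s,\bar s,g,N$, but not on frequencies or time intervals.

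\subsection{The Littlewood-Paley decomposition}
Let $0\leq\psi\leq1$ be smooth and radial, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. The letters $\lambda,\mu,\nu,\ell$ denote elements of $\{1,2,4,\dots\}$. Set $P_{\leq\lambda}=\psi(D/\lambda)$ and $P_\lambda=P_{\leq\lambda}-P_{\leq\lambda/2}$, where $P_{\leq r}=0$ for $r<1$. We write $u_\lambda=P_\lambda u$ and $u_{\leq\lambda}=P_{\leq\lambda}u$.

Let $\kappa\leq10^{-4}$ be a positive constant depending only on $n$, to be fixed in Lemma~\ref{l:energy}. Cover the support of the symbol of $P_\lambda$ by a family $\cB_\lambda$ of $O(1)$ balls $B$ of radius $\kappa\lambda$, with centers $\xi_B$ in that support. Thus $|\xi_B|\leq2\lambda$, and $|\xi_B|\geq\lambda/2$ if $\lambda>1$. A partition of unity, smooth on the scale $\lambda$, gives
\[
P_\lambda=\sum_{B\in\cB_\lambda}P_B,\qquad u_B:=P_Bu,
\]
where $u_B$ has spectrum in $B$ and $\|u_B\|_{L^2}\lesssim\|u_\lambda\|_{L^2}$. The multiplier $Q_B=\psi((D-\xi_B)/\kappa\lambda)$ equals $1$ on $B$ and is supported in the concentric ball $2B$. The kernels $K$ of $P_B$ and $Q_B$ satisfy $\|K\|_{L^1}+\lambda\|yK\|_{L^1}\lesssim1$. Finally, set
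\[
\DB=\partial_t+2\xi_B\cdot\nabla,\qquad\nabla_B=\nabla-i\xi_B.
\]
On functions with spectrum in $2B$, the operator $\nabla_B$ is a convolution with a kernel of $L^1$ norm at most $C_n\kappa\lambda$, where $C_n$ depends only on $n$.

\subsection{Strichartz bounds}
We use one classical estimate, see \cite{KT}. If $q=\frac{2n}{n-1}$ and $(i\partial_t+\Delta)w=F$ on an interval containing $t_0$, with $w(t_0)=0$, then
\[
\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^4_tL^q_x}\lesssim\|F\|_{L^{4/3}_tL^{q'}_x}.
\]
Since $n\geq2$ we have $q\leq4$. So if $F$ has spectrum in $\{|\xi|\leq3\lambda\}$, Bernstein's inequality gives
\begin{equation}\label{str}
\|w\|_{L^\infty_tL^2_x}\lesssim\lambda^{\frac{n-2}4}\|F\|_{L^{4/3}_{t,x}},\qquad
\|w\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-2}2}\|F\|_{L^{4/3}_{t,x}}.
\end{equation}

\section{Function spaces and a frequency localized formulation}\label{s:spaces}

Unless stated otherwise, space-time norms and double integrals are taken over $I\times\R^n$, where $I$ is a compact interval and $t_0$ is any point of $I$.

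\subsection{Time functions}

\begin{definition}
Let $B\in\cB_\lambda$. A \emph{$B$-curve} is a Lipschitz map $\gamma:\R\to\R^n$ with $|\dot\gamma-2\xi_B|\leq\lambda/20$. A \emph{time function} for $B$ is a Lipschitz function $a:\R^{1+n}\to[0,1]$ with
\[
\DB a\geq\frac\lambda{20}|\nabla a|\quad\text{a.e.}
\]
Taking the supremum over all time functions, we define
\[
\|v\|_{X_B}^2=\sup_a\iint\DB a\,|v|^2\,dxdt,\qquad
\|v\|_{S_B}=\|v\|_{X_B}+\lambda^{-\frac{n-1}4}\|v\|_{L^4_{t,x}}.
\]
Source terms are measured in the dual norm
\[
\|f\|_{Y_B}=\sup\Big\{\Big|\int_I\la f,w\ra\,dt\Big|:\ \|w\|_{S_B}\leq1,\ w\text{ has spectrum in }2B\Big\}.
\]
\end{definition}

The $X_B$ and $S_B$ norms are monotone in $|v|$ and invariant under spatial translations. Hence convolution with a kernel $K(x)$ has norm at most $\|K\|_{L^1}$ on both spaces. The norms are monotone and subadditive in $I$, and obey Fatou's lemma. Choosing $a=a(t)$ shows that $\|v\|_{L^\infty_tL^2_x}\leq\|v\|_{X_B}$.

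For a function $V$, let $[V]_B$ be the best constant in $\iint|V||v|^2\leq[V]_B\|v\|_{X_B}^2$. This quantity is also translation invariant, and by the Cauchy-Schwarz inequality
\begin{equation}\label{CS}
\iint|V||v||w|\,dxdt\leq[V]_B\|v\|_{X_B}\|w\|_{X_B}.
\end{equation}
By definition, every time function satisfies
\begin{equation}\label{a-weights}
[\DB a]_B\leq1,\qquad[\nabla a]_B\leq20\lambda^{-1}.
\end{equation}
All the time functions we need come from the next lemma.

\begin{lemma}\label{l:value}
Let $V\geq0$ be bounded and measurable on $I\times\R^n$, and uniformly Lipschitz in $x$. Suppose that $m>0$ and $\int_IV(t,\gamma(t))\,dt\leq m$ for every $B$-curve $\gamma$. Then there is a time function $a$ with $V\leq m\,\DB a$ a.e. In particular $[V]_B\leq m$.
\end{lemma}

\begin{proof}
We may take $m=1$. Extend $V$ by zero, and set
\[
a(t,x)=\sup\Big\{\int_{-\infty}^tV(r,\gamma(r))\,dr:\ \gamma\text{ is a $B$-curve},\ \gamma(t)=x\Big\}\in[0,1].
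\]
Translating the curves shows that $a$ is uniformly Lipschitz in $x$. Let $\tau>0$ and $|c-2\xi_B|\leq\lambda/20$. Continuing a curve from $(t,x)$ with velocity $c$ gives
\begin{equation}\label{dpp}
a(t+\tau,x+\tau c)\geq a(t,x)+\int_0^\tau V(t+r,x+rc)\,dr.
\end{equation}
Stopping a curve at time $t$ gives $a(t+\tau,x)\leq\sup_{|y-x|\leq5\lambda\tau}a(t,y)+\tau\|V\|_{L^\infty}$. These two inequalities show that $a$ is Lipschitz in $t$ as well.

Divide \eqref{dpp} by $\tau$ and let $\tau\to0$ in the sense of distributions. We obtain $\partial_ta+c\cdot\nabla a\geq V$ a.e. Minimizing over a countable dense set of $c$ yields $\DB a-\frac\lambda{20}|\nabla a|\geq V$.
\end{proof}

We will also use a commutator formula. If $A$ is convolution with a Schwartz kernel $K$, then
\begin{equation}\label{comm-id}
[A,b]w(x)=-\int_0^1\!\!\int K(y)\,y\cdot\nabla b(x-\theta y)\,w(x-y)\,dyd\theta.
\end{equation}
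For bounded Lipschitz $b$, translation invariance and \eqref{CS} then give
\begin{equation}\label{comm}
\iint|z|\,\big|[A,b]w\big|\,dxdt\leq\|yK\|_{L^1}[\nabla b]_B\|z\|_{X_B}\|w\|_{X_B}.
\end{equation}

\subsection{Bilinear $L^2_{t,x}$ bounds}
Let $B\in\cB_\lambda$ and $B'\in\cB_\mu$ with $\mu\leq\lambda$. We call these balls \emph{transversal} if $|\xi_B-\xi_{B'}|\geq\lambda/10$. This is automatic when $\lambda\geq8\mu$.

\begin{lemma}\label{l:bi}
Let $B,B'$ be transversal as above, and let $w$ have spectrum in $2B'$. Then for every $B$-curve $\gamma$,
\begin{equation}\label{trace}
\int_I|w(t,\gamma(t))|^2\,dt\lesssim\mu^{n-1}\lambda^{-1}\|w\|_{X_{B'}}^2.
\end{equation}
Consequently
\begin{equation}\label{bi}
\|vw\|_{L^2_{t,x}}\lesssim\mu^{\frac{n-1}2}\lambda^{-\frac12}\|v\|_{X_B}\|w\|_{X_{B'}}.
\end{equation}
\end{lemma}

\begin{proof}
Put $V(t,x)=\mu^n(1+\mu|x-\gamma(t)|)^{-n-1}$. Since $w$ has spectrum in $\{|\xi|\leq3\mu\}$, we have $|w(t,\gamma(t))|^2\lesssim\int V|w|^2\,dx$. If $\gamma'$ is a $B'$-curve, the component of $\dot\gamma-\dot\gamma'$ in the fixed direction $\xi_B-\xi_{B'}$ is at least $\frac\lambda5-\frac\lambda{20}-\frac\mu{20}\geq\frac\lambda{10}$. Hence
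\[
\int_IV(t,\gamma'(t))\,dt\lesssim\mu^{n-1}\lambda^{-1}.
\]
Now Lemma~\ref{l:value} for $B'$ gives \eqref{trace}. The function $|w|^2$ is bounded and uniformly Lipschitz in $x$ by Bernstein's inequality, so Lemma~\ref{l:value} for $B$, applied to $|w|^2$, gives \eqref{bi}.
\end{proof}

\subsection{The frequency localized form of the result}
Fix $\delta\in(0,\frac12)$ so that
\[
s_0:=\frac{n+1}2+\delta<s,
\]
and define
\[
\|u\|_\lambda=\sum_{B\in\cB_\lambda}\|u_B\|_{S_B},\qquad\|u\|_{S^\sigma}^2=\sum_\lambda\lambda^{2\sigma}\|u\|_\lambda^2.
\]
The multipliers $P_\mu$ and $P_{\leq\mu}$ are uniformly bounded in these norms. Since $s_0>1+\frac{n-1}4$, the sums $\sum_Bu_B$ and $\sum_B\nabla u_B$ converge absolutely in $L^4_{t,x}$ for $u\in S^{s_0}$. We have
\begin{equation}\label{embed}
\|u\|_{L^\infty_tH^\sigma_x}\lesssim\|u\|_{S^\sigma},\qquad
\|(u,\nabla u)\|_{L^4_{t,x}}+\|u\|_{L^\infty_tC_x^{1/2+\delta}}\lesssim\|u\|_{S^{s_0}}.
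\end{equation}

Call a positive sequence $\beta_\lambda$ \emph{admissible} if $\beta_\lambda\leq\beta_{2\lambda}\leq2^{\bar s}\beta_\lambda$. Such weights take the place of the frequency envelopes of \cite{Tao,IT}. Theorem~\ref{t:main} will follow from the next statement and a difference bound.

\begin{theorem}\label{t:fe}
In the setting of Theorem~\ref{t:main}(a), there is a global solution $u$ with data $u_0$ such that, for all compact intervals $I$ and all admissible $\beta$,
\begin{equation}\label{fe}
\sum_\lambda\beta_\lambda^2\|u\|_\lambda^2\lesssim\sum_\lambda\beta_\lambda^2\|P_\lambda u_0\|_{L^2}^2.
\end{equation}
\end{theorem}

To start the iteration in time we need a crude bound on short intervals.

\begin{lemma}\label{l:short}
a) If $v:I\to L^2$ is Lipschitz and has spectrum in $2B$, then $\|v\|_{S_B}<\infty$.

b) If $|I|\leq1$ and $\|u\|_{L^\infty_tH^{s+1}_x}+\|u_t\|_{L^\infty_tH^{s-1}_x}\leq A$, then
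\[
\|u\|_{S^{s_0}}\lesssim\|u(t_0)\|_{H^{s_0}}+|I|^{\frac14}A.
\]
\end{lemma}

\begin{proof}
Integrate $\DB(a|v|^2)$, first with $a=1$ on subintervals and then with a general time function. Using Bernstein's inequality for the $L^4_{t,x}$ norm, we get
\[
\|v\|_{S_B}\lesssim\|v(t_0)\|_{L^2}+\|v\|_{L^\infty_tL^2_x}^{\frac12}\|\DB v\|_{L^1_tL^2_x}^{\frac12}+(\lambda|I|)^{\frac14}\|v\|_{L^\infty_tL^2_x}.
\]
This proves (a). For $v=u_B$ the last two terms are $O(|I|^{\frac14}A\lambda^{-s})$, and (b) follows since $s_0<s$.
\end{proof}

\section{A paradifferential expansion of the equation}\label{s:exp}

\subsection{The structure of the nonlinearity}
Let $h=g-I_n$, and write \eqref{qnls} as
\begin{equation}\label{eq}
iu_t+\Delta u+\cN(u)=0,\qquad\cN(u)=\partial_j\big(h^{jk}(u)\partial_ku\big)+\cN_0(u).
\end{equation}
By Taylor's formula, each component of $\cN_0(u)$ is a finite sum of terms $\Gamma(u)\,\bfu\,\partial^{\alpha_1}\bfu\,\partial^{\alpha_2}\bfu$ with $|\alpha_1|,|\alpha_2|\leq1$. Here and below $\Gamma$ denotes various smooth functions.

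Let $U$ be a vector valued function whose components include those of $u$. We consider the real linear operators
\begin{equation}\label{L}
\cL v=\partial_j\big(h^{jk}(u)\partial_kv\big)+\cE v,
\end{equation}
where each component of $\cE v$ is a finite sum of terms
\begin{equation}\label{E}
\partial^{\alpha_4}\big(\Gamma(U)\,\partial^{\alpha_1}\bfU\,\partial^{\alpha_2}\bfU\,\partial^{\alpha_3}\bfv\big),\qquad
|\alpha_i|\leq1,\quad\sum|\alpha_i|\leq2,\quad|\alpha_3|+|\alpha_4|\leq1.
\end{equation}
For $U=(u,\tilde u)$, the difference $h(u)-h(\tilde u)$ is a sum of terms $\Gamma(U)\bfU(\bfu-\tilde\bfu)$. Expanding $\cN_0(u)-\cN_0(\tilde u)$ in the same way, we find that
\begin{equation}\label{diff}
\cN(u)-\cN(\tilde u)=\cL(u-\tilde u)
\end{equation}
for an operator of the form \eqref{L}.

\subsection{A quadrilinear bound}

\begin{lemma}\label{l:quad}
Let $\lambda_1\geq\lambda_2\geq\lambda_3\geq\lambda_4$, and let $z_i$ have spectrum in $2B_i$, where $B_i\in\cB_{\lambda_i}$. Then for any function $G$,
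\[
\Big|\iint G\,\bfz_1\bfz_2\bfz_3\bfz_4\,dxdt\Big|\lesssim
\lambda_1^{-1}\lambda_3^{\frac{n-1}2}\lambda_4^{\frac{n+1}2}\|G\|_{L^\infty_tC^{1/2}_x}\prod_{i=1}^4\|z_i\|_{S_{B_i}}.
\]
\end{lemma}

\begin{proof}
Normalize the five norms to be $1$, and let $\xi_i$ be the center of $B_i$. For $i<j$ we always have
\begin{equation}\label{pair}
\|z_iz_j\|_{L^2_{t,x}}\lesssim\lambda_j^{\frac{n-1}2}.
\end{equation}
Indeed, this follows from \eqref{bi} if $\lambda_i\geq8\lambda_j$, and from the $L^4_{t,x}$ bounds otherwise. For transversal balls, \eqref{bi} gives an additional factor $\lambda_i^{-1/2}$.

If $\lambda_4>2^{-10}\lambda_1$, we apply \eqref{pair} to $z_1z_3$ and $z_2z_4$. Suppose then that $\lambda_4\leq2^{-10}\lambda_1$. It suffices to improve the bound $(\lambda_3\lambda_4)^{\frac{n-1}2}$ by two factors $\lambda_1^{-1/2}$. Split $G=G^{lo}+G^{hi}$, with $G^{lo}=P_{\leq2^{-10}\lambda_1}G$.

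For $G^{hi}$ we use the pairs $z_1z_4$ and $z_2z_3$. One factor comes from $\|G^{hi}\|_{L^\infty}\lesssim\lambda_1^{-1/2}$, and the other from the transversality of $B_1$ and $B_4$.

The contribution of $G^{lo}$ vanishes unless
\begin{equation}\label{sum}
|\xi_1\pm\xi_2\pm\xi_3|\leq\lambda_1/100
\end{equation}
for some choice of signs. As $|\xi_1|\geq\lambda_1/2$, this forces $\lambda_2\geq\lambda_1/8$. If $B_3$ is transversal to $B_1$, the pairs $z_1z_3$ and $z_2z_4$ each give one factor.

Otherwise $|\xi_3-\xi_1|<\lambda_1/10$, so $\lambda_3\geq\lambda_1/4$. Then $B_2$ must be transversal to $B_1$. For if not, since $1\pm1\pm1\neq0$, the left side of \eqref{sum} would be at least $|\xi_1|-\lambda_1/5\geq3\lambda_1/10$. Now the pairs $z_1z_2$ and $z_3z_4$ each give one factor, and $\lambda_2\approx\lambda_3$.
\end{proof}

\subsection{The source terms}
At frequency $\lambda$ we use the truncated coefficients
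\[
h_\lambda=h(u_{\leq\lambda/16}).
\]

\begin{proposition}\label{p:source}
Let $\cL$ be as in \eqref{L}, with $\|U\|_{S^{s_0}}\leq\varepsilon\lesssim1$. Let $v\in S^{s_0}$ and $B\in\cB_\lambda$.

a) For every $B$-curve $\gamma$,
\[
\|h_\lambda\|_{L^\infty}+\lambda\int_I|h_\lambda(t,\gamma(t))|\,dt\lesssim\varepsilon^2.
\]

b) With $\theta_{\lambda\mu}=\min(\lambda/\mu,\mu/\lambda)^\delta$,
\begin{equation}\label{source}
\big\|P_B\cL v-\partial_j(h_\lambda^{jk}\partial_kv_B)\big\|_{Y_B}\lesssim\varepsilon^2\sum_\mu\theta_{\lambda\mu}\|v\|_\mu.
\end{equation}

c) If $U$ and $v$ have spectrum in $\{|\xi|\leq2\mu_0\}$ and $\lambda\geq2^7\mu_0$, then \eqref{source} holds with $(\mu_0/\lambda)^{\bar s+1}$ in place of $\theta_{\lambda\mu}$.
\end{proposition}

\begin{proof}
a) We have $|h_\lambda|\lesssim|u_{\leq\lambda/16}|^2$. The first bound follows from \eqref{embed}. For the second, \eqref{trace} gives
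\[
\|u_{\leq\lambda/16}(t,\gamma(t))\|_{L^2(I)}\lesssim\lambda^{-\frac12}\sum_\mu\mu^{\frac{n-1}2}\|u\|_\mu\lesssim\varepsilon\lambda^{-\frac12}.
\]

b) The function to be estimated equals
\begin{equation}\label{three}
P_B\cE v+\partial_j[P_B,h^{jk}(u)]\partial_kv+\partial_j\big((h^{jk}(u)-h_\lambda^{jk})\partial_kv_B\big).
\end{equation}
In the second term we use \eqref{comm-id}, noting that $\nabla h(u)$ is a sum of terms $\Gamma(u)\bfu\nabla\bfu$. In the third term we add $u_{\leq\lambda/16}$ to the components of $U$, and write $h(u)-h_\lambda$ as a sum of terms $\Gamma(U)\bfU(\bfu-\bfu_{\leq\lambda/16})$.

Pair \eqref{three} with a function $w$ as in the definition of $Y_B$, and move the outer operators to $w$. Expand the two explicit factors of $U$ into pieces $U_{B'}$, with frequencies $\nu_1$ and $\nu_2$, and expand $v$ into pieces with frequency $\mu$. In the third term $v_B$ is already such a piece, with $\mu=\lambda$. These expansions converge in $L^4_{t,x}$. We obtain integrals as in Lemma~\ref{l:quad}, with $G=\Gamma(U)$. For the commutator there is also an average over translations of the factors, which changes neither their norms nor their spectra.

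Set $\nu=\max(\nu_1,\nu_2)$ and $\Lambda=\max(\nu,\mu,\lambda)$. In each term of \eqref{three} the derivatives cost at most $O(\nu\Lambda)$:
\begin{itemize}
\item In the first term this follows from the constraints in \eqref{E}.
\item In the second they cost $\lambda\nu\mu$, and the kernel contributes $\|yK\|_{L^1}\lesssim\lambda^{-1}$.
\item In the third they cost $\lambda^2$, and $\nu>\lambda/16$.
\end{itemize}
Of the four frequencies, the third largest is at most $\nu$, and the smallest is at most $\min(\nu_1,\nu_2)$. So Lemma~\ref{l:quad} bounds each integral by a multiple of
\begin{equation}\label{each}
(\nu_1\nu_2)^{\frac{n+1}2}\|U\|_{\nu_1}\|U\|_{\nu_2}\|v\|_\mu\|G\|_{L^\infty_tC^{1/2}_x}
\lesssim\varepsilon^2(\nu_1\nu_2)^{-\delta}\|v\|_\mu\|G\|_{L^\infty_tC^{1/2}_x}.
\end{equation}
By \eqref{embed}, $G$ is bounded in $L^\infty_tC_x^{1/2+\delta}$. Summing over $\nu_1$ and $\nu_2$ gives $O(\varepsilon^2\|v\|_\mu)$, which is enough when $2^{-6}<\mu/\lambda<2^6$.

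For the other $\mu$ we gain a factor $\max(\lambda,\mu)^{-\delta}\leq\theta_{\lambda\mu}$. For the terms with $\nu>2^{-6}\max(\lambda,\mu)$ it comes from the sum over $\nu_1,\nu_2$. In the remaining terms $\Lambda=\max(\lambda,\mu)$. One factor then has spectrum in $\{|\xi|\geq\Lambda/3\}$, and the other three have spectrum in $\{|\xi|\leq3\Lambda/64\}$. So we may replace $G$ by $(1-P_{\leq\Lambda/16})G$, whose $C^{1/2}$ norm is $O(\Lambda^{-\delta})$.

c) Here $v_B=0$, and only the last case above occurs, with $\Lambda=\lambda$. For $k\geq1$ we have $\|\nabla^kU\|_{L^\infty}\lesssim\mu_0^{k-\frac12}$. By the chain rule $G$ obeys the same bounds, so
\[
\|(1-P_{\leq\lambda/16})G\|_{L^\infty_tC^{1/2}_x}\lesssim\lambda^{\frac12-k}\|\nabla^kG\|_{L^\infty}\lesssim(\mu_0/\lambda)^{k-\frac12}.
\]
We insert this in \eqref{each}, with $k\geq\bar s+2$.
\end{proof}

The estimate for the full nonlinearity follows by the usual telescoping argument.

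\begin{corollary}\label{c:source}
Let $u$ have compact spectrum, and $\|u\|_{S^{s_0}}\leq\varepsilon\lesssim1$. Then for $B\in\cB_\lambda$,
\[
\big\|P_B\cN(u)-\partial_j(h_\lambda^{jk}\partial_ku_B)\big\|_{Y_B}\lesssim\varepsilon^2\sum_\mu\omega_{\lambda\mu}\|u\|_\mu,\qquad
\omega_{\lambda\mu}:=\min\big((\lambda/\mu)^\delta,(\mu/\lambda)^{\bar s+1}\big).
\]
\end{corollary}

\begin{proof}
Write $\cN(u)$ as the finite sum of the differences $\cN(u_{\leq\mu_0})-\cN(u_{\leq\mu_0/2})$. By \eqref{diff}, each has the form $\cL u_{\mu_0}$ with $U=(u_{\leq\mu_0},u_{\leq\mu_0/2})$. If $P_Bu_{\mu_0}\neq0$ then $\mu_0\geq\lambda/2$, so $P_{\leq\lambda/16}u_{\leq\mu_0}=u_{\leq\lambda/16}$. The principal terms therefore add up to $\partial_j(h^{jk}_\lambda\partial_ku_B)$.

Now apply Proposition~\ref{p:source}(c) when $\mu_0\leq2^{-7}\lambda$, and part (b) otherwise. Here $\|u_{\mu_0}\|_\mu\lesssim\|u\|_\mu$, and $\|u_{\mu_0}\|_\mu=0$ unless $\mu_0/2\leq\mu\leq2\mu_0$.
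\end{proof}

\section{Density-flux relations for the paradifferential flow}\label{s:df}

In this section and the next we fix $B\in\cB_\lambda$, and drop the index $B$ from $X_B$, $S_B$, $Y_B$, $Q_B$ and $[\,\cdot\,]_B$. We may work with scalar functions. Now $h=(h^{jk}(t,x))$ denotes any real symmetric matrix which is bounded, measurable and uniformly Lipschitz in $x$. The operator $\Pi$ is either the identity or $P_{\leq\ell}$, and constants will not depend on $\ell$. Our aim is the following linear estimate.

\begin{theorem}\label{t:para}
There is $\eta>0$ with the following property. Suppose that
\begin{equation}\label{h}
\|h\|_{L^\infty}\leq\eta,\qquad\int_I|h(t,\gamma(t))|\,dt\leq\lambda^{-1}\quad\text{for all $B$-curves }\gamma.
\end{equation}
Let $v:I\to L^2$ be Lipschitz, with spectrum in $B$, and solve
\begin{equation}\label{para}
(i\partial_t+\Delta)v+\Pi\partial_j(h^{jk}\partial_k\Pi v)=f.
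\end{equation}
Then
\[
\|v\|_S\lesssim\|v(t_0)\|_{L^2}+\|f\|_Y.
\]
\end{theorem}

Since $v=Qv$, applying $Q$ to \eqref{para} gives
\begin{equation}\label{paraR}
(i\partial_t+\Delta)v=Rv+Qf,\qquad R=A_jh^{jk}A_k,\quad A_j=-i\partial_j\Pi Q.
\end{equation}
The multipliers $A_j$ are self-adjoint. They vanish unless $\ell\gtrsim\lambda$, so their kernels satisfy $\|K\|_{L^1}\lesssim\lambda$ and $\|yK\|_{L^1}\lesssim1$.

\subsection{The mass identity}
Let $v,w:I\to L^2$ be Lipschitz with spectrum in $2B$, and set $F_v=(i\partial_t+\Delta)v$ and $F_w=(i\partial_t+\Delta)w$. For a real, bounded, Lipschitz function $b$, one integration by parts gives, for almost every $t$,
\begin{equation}\label{df}
\begin{aligned}
\frac d{dt}\la bv,w\ra={}&\int\DB b\;v\bar w\,dx-i\int\nabla b\cdot\big(\nabla_Bv\,\bar w-v\,\overline{\nabla_Bw}\big)\,dx\\
&-i\la F_v,bw\ra+i\la bv,F_w\ra.
\end{aligned}
\end{equation}
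By \eqref{CS}, the flux term satisfies
\begin{equation}\label{flux}
\iint|\nabla b|\,\big|\nabla_Bv\,\bar w-v\,\overline{\nabla_Bw}\big|\,dxdt\leq2C_n\kappa\lambda[\nabla b]\,\|v\|_X\|w\|_X.
\end{equation}
For the metric we use $A_j(bw)=bA_jw+[A_j,b]w$ and \eqref{comm}, which give
\begin{equation}\label{metric}
\int_I\big|\la Rv,bw\ra-\la bh^{jk}A_kv,A_jw\ra\big|\,dt\lesssim\lambda\|h\|_{L^\infty}[\nabla b]\,\|v\|_X\|w\|_X.
\end{equation}

\subsection{The energy bound}
As in \cite{IT-1D,IT}, it is convenient to measure the source through its product with the solution.

\begin{lemma}\label{l:energy}
Let $\kappa$ and then $\eta$ be small enough, and let $\|h\|_{L^\infty}\leq\eta$. If $v:I\to L^2$ is Lipschitz, has spectrum in $2B$ and solves $(i\partial_t+\Delta)v=Rv+F$, then
\[
\|v\|_X^2\lesssim\|v(t_0)\|_{L^2}^2+\|Fv\|_{L^1_{t,x}}.
\]
\end{lemma}

\begin{proof}
Take $w=v$ in \eqref{df}. The last two terms add up to $2\Im\la Rv+F,bv\ra$. Since $R$ is symmetric, the choice $b=1$ gives
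\[
\|v\|_{L^\infty_tL^2_x}^2\leq\|v(t_0)\|_{L^2}^2+2\|Fv\|_{L^1_{t,x}}.
\]
Next let $b=a$ be a time function, and integrate over $I$. The quantity $\la ah^{jk}A_kv,A_jv\ra$ is real. So \eqref{a-weights}, \eqref{flux} and \eqref{metric} yield
\[
\iint\DB a\,|v|^2\,dxdt\leq\|v\|_{L^\infty_tL^2_x}^2+2\|Fv\|_{L^1_{t,x}}+(40C_n\kappa+C\eta)\|v\|_X^2.
\]
Fix $\kappa$ with $40C_n\kappa\leq\frac14$, and then $\eta$ with $C\eta\leq\frac14$. Take the supremum over $a$. The last term can be absorbed, because it is finite by Lemma~\ref{l:short}(a).
\end{proof}

\section{Strichartz bounds for the paradifferential flow}\label{s:str}

\begin{lemma}\label{l:L4}
Under the hypotheses of Theorem~\ref{t:para},
\[
\|v\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-1}4}\big(\|v\|_X+\|f\|_Y\big).
\]
\end{lemma}

\begin{proof}
Normalize so that $\|v\|_X+\|f\|_Y=1$.

\medskip

\emph{I. The slabs.} By \eqref{h} and Lemma~\ref{l:value}, there is a time function $a$ with $\lambda|h|\leq\DB a$. Let $\chi\in C_c^\infty(\R)$ satisfy $0\leq\chi\leq1$, with $\chi=1$ on $[-\frac12,\frac12]$, and set
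\[
\chi_m=\chi(\lambda a-m),\qquad m=0,1,\dots,\lambda.
\]
At every point one of these $\lambda+1$ functions equals $1$, so $|v|^4\leq\sum_m|\chi_mv|^4$. It therefore suffices to prove that, for each $b=\chi_m$,
\begin{equation}\label{slab}
\|bv\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-2}4}.
\end{equation}

Choose a smooth nondecreasing $\Phi:\R\to[0,1]$ with $\chi+|\chi'|\lesssim\Phi'$. Then $a_m=\Phi(\lambda a-m)$ is again a time function, and
\[
|\DB b|+\lambda|\nabla b|+\lambda^2b|h|\lesssim\Phi'(\lambda a-m)\,\lambda\,\DB a=\DB a_m.
\]
By \eqref{a-weights} we conclude that
\begin{equation}\label{slab-weights}
[\DB b]+\lambda[\nabla b]+\lambda^2[bh]\lesssim1.
\end{equation}
We now write $bv=Q(bv)-e$, where $e=[Q,b]v$, and bound the two parts.

\medskip

\emph{II. The commutator.} We have $\|e\|_X\lesssim1$, and $\|e\|_{L^\infty}\lesssim\|v\|_{L^\infty}\lesssim\lambda^{n/2}$. Applying \eqref{comm} with $z=e$ gives
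\[
\|e\|_{L^2_{t,x}}^2\lesssim\lambda^{-1}[\nabla b]\lesssim\lambda^{-2}.
\]
Hence $\|e\|_{L^4_{t,x}}^4\lesssim\lambda^{n-2}$, as required.

\medskip

\emph{III. The main part.} Let $\phi$ be a test function with $\|\phi\|_{L^{4/3}_{t,x}}=1$, and solve the flat equation
\[
(i\partial_t+\Delta)w=Q\phi,\qquad w(t_0)=0.
\]
By \eqref{str}, $\|w\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-2}2}$. Lemma~\ref{l:energy} with $h=0$ then gives $\|w\|_X^2\lesssim\|Q\phi\|_{L^{4/3}_{t,x}}\|w\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-2}2}$. Together these show that
\[
\|w\|_S\lesssim\lambda^{\frac{n-2}4}.
\]

Integrate \eqref{df} over $I$, with $F_v=Rv+Qf$ and $F_w=Q\phi$. The last term gives $i\int_I\la Q(bv),\phi\ra\,dt$. Every other term is $O(\|w\|_S)$:
\begin{itemize}
\item For the boundary terms we use the $L^\infty_tL^2_x$ bounds.
\item For the two integrals on the first line we use \eqref{CS}, \eqref{flux} and \eqref{slab-weights}.
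\item For $\la Rv,bw\ra$, \eqref{CS} and \eqref{metric} give the bound $(\lambda^2[bh]+\lambda[\nabla b])\|w\|_X$, and \eqref{slab-weights} applies.
\item For $\la Qf,bw\ra=\la f,Q(bw)\ra$ we use $\|Q(bw)\|_S\lesssim\|w\|_S$.
\end{itemize}
By duality $\|Q(bv)\|_{L^4_{t,x}}\lesssim\lambda^{\frac{n-2}4}$, which proves \eqref{slab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:para}]
For a suitable function $\zeta$ with $|\zeta|=1$ we have
\[
\|(Qf)v\|_{L^1_{t,x}}=\int_I\la f,Q(\zeta v)\ra\,dt\lesssim\|f\|_Y\|v\|_S.
\]
So Lemma~\ref{l:L4}, and Lemma~\ref{l:energy} applied to \eqref{paraR}, give
\[
\|v\|_S^2\lesssim\|v\|_X^2+\|f\|_Y^2\lesssim\|v(t_0)\|_{L^2}^2+\|f\|_Y\|v\|_S+\|f\|_Y^2.
\]
Since $\|v\|_S$ is finite, the theorem follows.
\end{proof}

\section{The global well-posedness result}\label{s:gwp}

Below, $\varepsilon_1$ is a small constant and $\epsilon\ll\varepsilon_1$. By Proposition~\ref{p:source}(a), the coefficients $h_\lambda$ satisfy \eqref{h} whenever $\|u\|_{S^{s_0}}\lesssim\varepsilon_1$.

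\subsection{$L^2$ bounds for differences}

\begin{proposition}\label{p:lin}
Let $\cL$ be as in \eqref{L}, with $\|U\|_{S^{s_0}}\leq\varepsilon_1$. If $v\in S^{s_0}$ solves $iv_t+\Delta v+\cL v=0$ on $I$, then $\|v\|_{S^0}\lesssim\|v(t_0)\|_{L^2}$.
\end{proposition}

\begin{proof}
Since $\cL v\in L^\infty_t(H^{-1}+L^1)\subset L^\infty_tH^{-s}$, each $v_B$ is Lipschitz with values in $L^2$. Theorem~\ref{t:para}, with $\Pi$ the identity, and Proposition~\ref{p:source}(b) give
\[
\|v\|_\lambda\lesssim\|v_\lambda(t_0)\|_{L^2}+\varepsilon_1^2\sum_\mu\theta_{\lambda\mu}\|v\|_\mu.
\]
The matrix $(\theta_{\lambda\mu})$ is bounded on square summable sequences by Schur's test, so the last term can be absorbed.
\end{proof}

By \eqref{diff}, this applies to the difference of two solutions of \eqref{eq} whose $S^{s_0}$ norms are at most $\varepsilon_1/2$.

\subsection{A-priori bounds for the truncated flow}
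Let $\Pi=P_{\leq\ell}$, and consider
\begin{equation}\label{trunc}
iu_t+\Delta u+\Pi\cN(\Pi u)=0,\qquad u(0)=\Pi u_0.
\end{equation}
This is an ordinary differential equation in the space of $L^2$ functions with spectrum in $\{|\xi|\leq2\ell\}$. Its vector field is Lipschitz on bounded sets.

\begin{proposition}\label{p:trunc}
If $\|u_0\|_{H^s}\leq\epsilon$, then the solution to \eqref{trunc} is global and satisfies \eqref{fe}, uniformly in $\ell$.
\end{proposition}

\begin{proof}
Suppose first that $u$ exists on $I=[-T,T]$ and that $\|u\|_{S^{s_0}}\leq\varepsilon_1$ there. Then $u_B$ solves \eqref{para} with
\[
h=h(P_{\leq\lambda/16}\Pi u),\qquad f=-\Pi\big(P_B\cN(\Pi u)-\partial_j(h^{jk}\partial_k\Pi u_B)\big).
\]
Theorem~\ref{t:para}, and Corollary~\ref{c:source} applied to $\Pi u$, give
\[
\|u\|_\lambda\lesssim\|P_\lambda u_0\|_{L^2}+\varepsilon_1^2\sum_\mu\omega_{\lambda\mu}\|u\|_\mu.
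\]
For admissible $\beta$ we have $\beta_\lambda\omega_{\lambda\mu}\leq\theta_{\lambda\mu}\beta_\mu$, and only finitely many $\|u\|_\mu$ are nonzero. So Schur's test yields \eqref{fe} on $I$. In particular $\|u\|_{S^{s_0}}\leq C_0\epsilon$, with $C_0$ independent of $\ell$ and $T$.

It remains to verify the assumption for all $T$. There are $\tau$ and $A$, depending on $\ell$, such that any data of $L^2$ norm at most $1$ at a time $t_0$ give a solution on $J=[t_0-\tau,t_0+\tau]$, with
$\|u\|_{L^\infty_tH^{s+1}_x}+\|u_t\|_{L^\infty_tH^{s-1}_x}\leq A$.
After decreasing $\tau$, Lemma~\ref{l:short}(b) gives
\[
\|u\|_{S^{s_0}(J)}\lesssim\|u(t_0)\|_{H^{s_0}}+\epsilon,
\]
with a constant independent of $\ell$. With $t_0=0$ this verifies the assumption for $T=\tau$. If it holds for some $T$, we take $t_0=\pm T$ and use subadditivity to get
\[
\|u\|_{S^{s_0}([-T-\tau,T+\tau])}\lesssim(C_0+1)\epsilon.
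\]
For $\epsilon$ small, independently of $\ell$, the assumption therefore holds for $T+\tau$. We conclude by induction.
\end{proof}

\subsection{Rough solutions as limits: Proof of Theorem~\ref{t:fe}}
Let $u^\ell$ solve \eqref{trunc}. These functions are bounded in $L^\infty(\R;H^s)$, and their time derivatives are bounded in $L^\infty(\R;H^{-s})$. By the Arzel\`a-Ascoli and Rellich theorems, a subsequence converges to some $u$ in $C_{loc}(\R;H^{s_0}_{loc})$, and weakly in $H^s$ at each time. The functions $\Pi u^\ell$ have the same limit.

Since $s_0>\max(1,\frac n2)$, it follows that $\cN(\Pi u^\ell)\to\cN(u)$ as distributions. This sequence is bounded in $L^\infty_tH^{-s}_x$, so $\Pi\cN(\Pi u^\ell)$ has the same limit. Thus $u$ solves \eqref{eq} with data $u_0$. Finally $u_B^\ell\to u_B$ pointwise, and \eqref{fe} follows from Fatou's lemma. \qed

\subsection{Regularity, continuous dependence and uniqueness}
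We now prove Theorem~\ref{t:main}(a). Each $u_\lambda$ is continuous in time with values in $L^2$, so \eqref{fe} with $\beta_\lambda=\lambda^\sigma$ gives (i). Proposition~\ref{p:lin} gives the Lipschitz bound in (ii). In particular, $u$ does not depend on the subsequence chosen above.

For continuity, let $u_0^k\to u_0$ in $H^s$ within the ball of radius $\epsilon$. Use \eqref{fe} with the admissible weight $\beta_\lambda=\lambda^s\min(1,\lambda/\lambda_0)$ for frequencies above $\lambda_0$, and the Lipschitz bound for the others. This gives
\[
\limsup_{k\to\infty}\|u^k-u\|_{L^\infty(\R;H^s)}^2\lesssim\sum_\lambda\min(1,\lambda/\lambda_0)^2\lambda^{2s}\|P_\lambda u_0\|_{L^2}^2.
\]
The right side tends to zero as $\lambda_0\to\infty$, which completes (ii). Applying (i) and (ii) to the data $P_{\leq\ell}u_0$ proves the second statement in (iii).

For the first statement, let $\tilde u\in L^\infty(J;H^{s+1})$ be a solution with data $u_0$. The equation gives $\tilde u_t\in L^\infty(J;H^{s-1})$, so the set of times at which $\tilde u=u$ is closed in $J$. Let $t_0$ be in this set. By Lemma~\ref{l:short}(b), $\|\tilde u\|_{S^{s_0}(I)}\lesssim\epsilon$ on a small neighborhood $I$ of $t_0$ in $J$. Then $\tilde u=u$ on $I$ by Proposition~\ref{p:lin}. The set is therefore also open, and equals $J$.

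\subsection{Scattering}
By \eqref{fe} and \eqref{embed}, $u$ is bounded and $u,\nabla u\in L^4(\R^{1+n})$. Hence $\cN(u)=F_0+\operatorname{div}F_1$ with $F_0,F_1\in L^{4/3}(\R^{1+n})$. By \eqref{str},
\[
\|e^{-it_2\Delta}u_\lambda(t_2)-e^{-it_1\Delta}u_\lambda(t_1)\|_{L^2}\lesssim\lambda^{\frac{n+2}4}\|(F_0,F_1)\|_{L^{4/3}([t_1,t_2]\times\R^n)}.
\]
So each $e^{-it\Delta}u_\lambda(t)$ converges in $L^2$ as $t\to\pm\infty$. Since $\sum_\lambda\lambda^{2s}\|u_\lambda\|_{L^\infty(\R;L^2)}^2<\infty$, the function $e^{-it\Delta}u(t)$ converges in $H^s$. For two solutions we have $\|u_\pm-\tilde u_\pm\|_{H^s}\leq\|u-\tilde u\|_{L^\infty(\R;H^s)}$, so (iv) follows from (ii).

\subsection{The equation \eqref{dqnls}}
Consider the system for $U=(U_0,\dots,U_n)$ given by
\[
\begin{aligned}
i\partial_tU_0+g^{jk}(U)\partial_j\partial_kU_0&=N(U),\\
i\partial_tU_l+g^{jk}(U)\partial_j\partial_kU_l&=\partial_l[N(U)]-\partial_l[g^{jk}(U)]\,\partial_jU_k,\qquad1\leq l\leq n.
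\end{aligned}
\]
This is a cubic equation of type \eqref{qnls}, and $(u,\partial u)$ solves it whenever $u$ is a regular solution of \eqref{dqnls}. Apply part (a) with exponents $s-1$ and $\bar s-1$ to the data $(u_0,\partial u_0)$.

The nonlinearity $\cN$ of the system preserves the linear constraints $U_l=\partial_lU_0$, and so do $\Delta$ and $\Pi$. The constraints thus hold for the truncated flow \eqref{trunc}, and for its limit. Hence $u=U_0$ solves \eqref{dqnls}, and has all the properties in Theorem~\ref{t:main}, except that the Lipschitz bound is in $H^1$.

To obtain it in $L^2$, let $v=u-\tilde u$ be the difference of two such solutions. Then
\[
iv_t+\partial_j\big(g^{jk}(U)\partial_kv\big)=\partial_j[g^{jk}(U)]\partial_kv-\big(g^{jk}(U)-g^{jk}(\tilde U)\big)\partial_j\tilde U_k+N(U)-N(\tilde U).
\]
Since $U-\tilde U=(v,\partial v)$, the right side is a sum of terms of the form \eqref{E}, with $(U,\tilde U)$ in place of $U$. So Proposition~\ref{p:lin} applies, and the proof of Theorem~\ref{t:main} is complete. \qed

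\end{document}
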